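\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks=true]{hyperref}

\newcommand\res{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\calA{\mathcal{A}}
\newcommand\calD{\mathcal{D}}
\newcommand\calE{\mathcal{E}}
\newcommand\calH{\mathcal{H}}
\newcommand\calL{\mathcal{L}}
\newcommand\calP{\mathcal{P}}
\newcommand\calQ{\mathcal{Q}}
\newcommand\calR{\mathcal{R}}
\newcommand\calW{\mathcal{W}}
\newcommand\Hn{\mathcal{H}^{n-1}}
\newcommand\Msym{\mathbb{R}^{n\times n}_{\mathrm{sym}}}
\newcommand\Div{\operatorname{div}}
\newcommand\Divj{\operatorname{div}^j}
\newcommand\Per{\operatorname{Per}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
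\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\Large Quasistatic brittle fracture with non-interpenetration\\[1mm]
in linearized elasticity}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.85\textwidth}
A model of fracture in geometrically linear elasticity should prevent the lips of a crack from passing through each other. This is expressed by the contact condition $[u]\cdot\nu\ge0$, which is not compatible with the jump transfer argument used to construct crack evolutions.
We prove that quasistatic evolutions with this condition exist in every dimension, for convex energies with $p$-growth and without assumptions on the shape of the cracks. Displacements are confined by a uniform bound; without one the contact condition is not closed.
We show that time-discrete cracks are created without loss of area, and hence contain large pieces of almost flat Lipschitz graphs. Competitors are moved onto these graphs, and the overlaps which arise are drained by piecewise constant divergence-free fields built on the Freudenthal partition.
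\end{minipage}
\end{center}

\section{Introduction}

In the theory of brittle fracture of Francfort and Marigo \cite{FM}, a crack grows so as to minimize at each time, among all cracks which contain the previous ones, the sum of the elastic energy and of the area. In a geometrically linear setting the energy of a displacement $u:\Omega\to\R^n$ which jumps on a crack $\Gamma$ is
\begin{equation}\label{e:griffith}
\int_\Omega W(x,e(u))\,dx+\Hn(\Gamma),
\end{equation}
where $e(u)$ is the symmetric part of the gradient and $W$ is convex with $p$-growth. This expression does not distinguish opening from overlapping, so that under compression the two lips of a crack cross. To exclude this one imposes the linearized non-interpenetration condition
\begin{equation}\label{e:contact}
[u]\cdot\nu_u\ge0\qquad\Hn\text{-a.e. on }J_u .
\end{equation}
Here $J_u$ is the jump set, $\nu_u$ its normal, and $[u]$ the jump. The first mathematical question about the resulting model is whether it has solutions in continuous time.

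Without \eqref{e:contact}, existence was proven for planar cracks with a bounded number of components by Dal Maso and Toader \cite{DT} in antiplane shear and by Chambolle \cite{Ch03} in plane elasticity. Francfort and Larsen \cite{FL} treated arbitrary cracks in the scalar case by means of their jump transfer lemma. Their method was extended to nonlinear elasticity in \cite{DFT}. Friedrich and Solombrino \cite{FS} extended it to linearized elasticity in dimension two, using a piecewise Korn inequality. In finite elasticity, Dal Maso and Lazzaroni \cite{DL} obtained evolutions which satisfy the Ciarlet--Ne\v cas injectivity condition, for deformations confined to a compact set. In that setting the full gradient is controlled and the constraint is of a different nature.

Much less is known on \eqref{e:contact}. The density theorems for \eqref{e:griffith}, see \cite{Ch04,Iur,CFI,CC}, do not preserve it. Chambolle, Conti and Francfort \cite{CCF} constructed approximations which respect it, and derived a phase-field approximation of the static problem, in dimension two and under a uniform bound on the displacement. Its derivation from nonlinear elasticity is studied in \cite{ADF}. To our knowledge, no existence result for evolutions with \eqref{e:contact} and arbitrary cracks was available, even for $n=2$.

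The difficulty is structural. Evolutions are obtained as limits of time-discrete ones, and one has to show that minimality passes to the limit. Jump transfer does this by moving the jump of a competitor from the limit crack to the approximating cracks, whatever their shape. With \eqref{e:contact} the shape matters. A horizontal segment in the plane allows its lips to slide. A zigzag with slopes $\pm1$ and arbitrarily small teeth allows a relative translation $b$ only if $b_2\ge|b_1|$. A second obstruction appears for $n\ge3$. A competitor may push material through thin cracked tubes which cross any given surface, so that it cannot be cut and regularized without creating an overlap.

We prove here that evolutions exist for all $n\ge2$ and $p>1$ (Theorem \ref{t:main}). As in \cite{CCF,DL}, the displacements are confined by a uniform bound, which is part of the model and may be arbitrarily large (see Remark \ref{r:confine}). The proof reverses the usual order. Before knowing that the limit is stable, we show that each portion of the limit crack is approximated with almost no excess of area at the time at which it is created. Zigzags are thus excluded, and a slicing argument yields large pieces of almost flat Lipschitz graphs inside the discrete cracks. We then transfer competitors onto these graphs. The material which would overlap is led into a slight opening of the crack, along a network of small area in which it moves by rigid translations.

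In closing we mention the ideas that we take from other work. The discrete scheme and the definition of the limit crack are those of \cite{FL}. That convergence of the surface energies can be used to prove stability was recently exploited by Crismale and Friedrich \cite{CF} for cohesive fracture. Our flatness result is related to a theorem of Chang, D\k{a}browski, Orponen and Villa \cite{CDOV} on planar sets of almost maximal Favard length, although our proof uses the displacement and is different. The piecewise constant fields are divergence-free Raviart--Thomas elements \cite{RT} on the Freudenthal partition, which was used for the approximation of \eqref{e:griffith} by Conti, Focardi and Iurlano \cite{CFI}. The only Korn-type inequality with cracks that we need is the one of Cagnetti, Chambolle and Scardia \cite{CCS}.

The paper is organized as follows. Section \ref{s:notation} collects the notation, the known results that we use, and the assumptions on the model. Theorem \ref{t:main} is stated and proven in Section \ref{s:main}.

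\section{Notation}\label{s:notation}

We write $x=(x',x_n)$ for points of $\R^n$, $n\ge2$, and $|x'|_\infty:=\max_{j<n}|x_j|$. The side of a cube $Q$ is $\ell(Q)$, and $|E|$ is the Lebesgue measure of $E$ in the space which contains it. The letter $c$ denotes constants which may change from line to line.

The Freudenthal partition of a cube $p_0+[0,l]^d$ consists of $d!$ simplexes of equal volume, one for each permutation $\sigma$ of $\{1,\dots,d\}$. The simplex of $\sigma$ has vertices $p_i:=p_0+l\sum_{j\le i}e_{\sigma(j)}$, $i=0,\dots,d$.

For $BV$ functions, sets of finite perimeter and rectifiable sets we refer to \cite{AFP}. Let $E\subset\R^d$ have finite measure and finite perimeter. The maximal dyadic cubes $Q$ with $|E\cap Q|>2^{-d-1}|Q|$ are disjoint, cover almost all of $E$, and obey $|E\cap Q|\le|Q|/2$. The relative isoperimetric inequality then gives the boxing inequality
\begin{equation}\label{e:boxing}
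\sum_Q\ell(Q)^{d-1}\le c\Per(E).
\end{equation}

The space $SBD(\Omega)$ consists of the $u\in L^1(\Omega;\R^n)$ whose distributional strain is a finite measure of the form
\[
Eu=e(u)\calL^n+[u]\odot\nu_u\,\Hn\res J_u .
\]
One writes $u\in SBD^p(\Omega)$ if moreover $e(u)\in L^p$ and $\Hn(J_u)<\infty$. We set
\[
\Divj u:=[u]\cdot\nu_u\,\Hn\res J_u=\Div u-\operatorname{Tr}e(u)\,\calL^n ,
\]
so that \eqref{e:contact} reads $\Divj u\ge0$. Let $\xi$ be a unit vector. On almost every line parallel to $\xi$ the function $u\cdot\xi$ is in $SBV$, its approximate derivative is $e(u)\xi\cdot\xi$, and its jumps lie in $J_u$; see \cite{ACD}. We shall use the following two results.

\begin{theorem}[{\cite[Theorem 1.1]{BCD}}]\label{t:compact}
Let $\Omega$ be bounded and open, and let $p>1$. Let $u_k\in SBD^p(\Omega)$ be such that $\|u_k\|_{L^\infty}+\|e(u_k)\|_{L^p}+\Hn(J_{u_k})$ is bounded. Then a subsequence converges in $L^1$ to some $u\in SBD^p(\Omega)$, with $e(u_k)\rightharpoonup e(u)$ in $L^p$ and $\Hn(J_u\cap O)\le\liminf_k\Hn(J_{u_k}\cap O)$ for all open $O\subset\Omega$.
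\end{theorem}

In this situation $\Divj u_k\to\Divj u$ distributionally, so \eqref{e:contact} is preserved. Moreover $\Hn(J_u\setminus K)\le\liminf_k\Hn(J_{u_k}\setminus K)$ for each Borel set $K$ with $\Hn(K)<\infty$, as one sees by approximating $K$ with compact subsets.

\begin{theorem}[{\cite[Theorem 4.1]{CCS}}]\label{t:CCS}
Let $A\subset\R^n$ be a bounded Lipschitz domain and let $p>1$. There is $c=c(A,p)$ such that for each $u\in SBD^p(A)$ there are $\omega\subset A$ and $w\in W^{1,p}(A;\R^n)$ with $w=u$ on $A\setminus\omega$, $\Per(\omega)\le c\Hn(J_u)$ and $\|e(w)\|_{L^p}\le c\|e(u)\|_{L^p}$.
\end{theorem}

We now describe the model. Let $\Omega\subset\R^n$ be a bounded Lipschitz set. The displacement is prescribed on an open set $U\subset\Omega$. We assume that near each point of $\Omega\cap\partial U$ the set $U$ is, after a rotation, the subgraph of a $C^1$ function. A \emph{crack} is a countably $(n-1)$-rectifiable Borel subset of $\Omega\setminus U$ of finite $\Hn$ measure. In particular cracks may run along $\partial U$. Inclusions between cracks are meant up to $\Hn$-null sets.

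Let $p>1$. The density $W:\Omega\times\Msym\to[0,\infty)$ is measurable in $x$, and convex and $C^1$ in $\xi$. We assume that, for some $0<\alpha\le\min\{1,p-1\}$,
\begin{equation}\label{e:W}
\begin{gathered}
c^{-1}|\xi|^p-c\le W(x,\xi)\le c(1+|\xi|^p),\\
|\partial_\xi W(x,\xi)-\partial_\xi W(x,\xi')|\le c(1+|\xi|+|\xi'|)^{p-1-\alpha}|\xi-\xi'|^\alpha .
\end{gathered}
\end{equation}
This includes inhomogeneous and anisotropic linear elasticity. The loading is a map $g\in W^{1,1}(0,T;W^{1,p}(\Omega;\R^n))$. The displacement at time $t$ is $u=g(t)+w$, where, for a fixed $M>0$, $w$ belongs to the convex set
\[
\calA:=\{w\in SBD^p(\Omega):\ w=0\text{ on }U,\ |w|\le M,\ \Divj w\ge0\}.
\]
Since $g(t)$ does not jump, $u$ satisfies \eqref{e:contact}. The elastic energy, the stress and the power of the loading are
\begin{gather*}
\calW(t,w):=\int_\Omega W(x,e(g(t)+w))\,dx,\qquad
S(t,w):=\partial_\xi W(\cdot,e(g(t)+w)),\\
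P(t,w):=\int_\Omega S(t,w):e(\dot g(t))\,dx .
\end{gather*}
For fixed $w$ one has $\calW(t,w)-\calW(s,w)=\int_s^tP(\tau,w)\,d\tau$. A pair $(w,K)$ is \emph{stable at time $t$} if $w\in\calA$, $K$ is a crack, $J_w\subset K$, and
\begin{equation}\label{e:stable}
\calW(t,w)\le\calW(t,v)+\Hn(J_v\setminus K)\qquad\text{for all }v\in\calA .
\end{equation}
Taking $v=0$, one sees that the strains of stable pairs are uniformly bounded in $L^p$.

\section{The main result}\label{s:main}

\begin{theorem}\label{t:main}
Let $n\ge2$, and let $\Omega,U,W,g,M$ be as in Section \ref{s:notation}. Let $(w_0,\Gamma_0)$ be stable at time $0$. Then there is a family $(w(t),\Gamma(t))$, $t\in[0,T]$, with $(w(0),\Gamma(0))=(w_0,\Gamma_0)$, such that the following properties hold:
\begin{itemize}
\item[\rm(1)] $\Gamma(s)\subset\Gamma(t)$ for $s\le t$;
\item[\rm(2)] $(w(t),\Gamma(t))$ is stable at time $t$ for every $t$, and in particular $u(t):=g(t)+w(t)$ satisfies \eqref{e:contact};
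\item[\rm(3)] the energy $\calE(t):=\calW(t,w(t))+\Hn(\Gamma(t))$ satisfies
\[
\calE(t)=\calE(0)+\int_0^tP(\tau,w(\tau))\,d\tau\qquad\text{for every }t .
\]
\end{itemize}
\end{theorem}

\begin{remark}\label{r:confine}
Without a bound on the displacement, \eqref{e:contact} is not closed along sequences of bounded energy (compare \cite{ADF}). In $(0,1)\times(-1,1)$ let $u_k=0$ for $x_2<0$, $u_k=ke_1$ for $0<x_2<x_1/k$, and $u_k=-e_2$ for $x_2>x_1/k$. Then $e(u_k)=0$, $\calH^1(J_{u_k})\le3$ and $\Divj u_k=0$. The limit in measure has $[u]\cdot\nu_u=-1$. The bound $|u-g(t)|\le M$ prevents this ejection of thin wedges. Given the datum on $U$, one can take $g$ supported in an arbitrarily small neighborhood of $U$, and elsewhere the bound is then $|u|\le M$.
\end{remark}

\begin{remark}
Stable initial data exist, since by Theorem \ref{t:compact} the energy at time $0$ has a minimizer. The proof also shows that the usual incremental scheme converges. Along a subsequence, at all dyadic times, the displacements converge in $L^1$, the stresses converge strongly in $L^{p'}$, and the elastic and surface energies converge separately.
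\end{remark}

As explained in the Introduction, the proof has two independent ingredients. Theorem \ref{t:transfer} transfers competitors to cracks which contain almost flat graphs. Theorem \ref{t:flat} finds such graphs in jump sets of almost minimal area. They are combined by means of an estimate on the area of the discrete cracks at the time of their creation.

Let $(K_h)$ be a sequence of cracks, $x\in\Omega$, $\nu$ a unit vector and $\delta>0$. We say that $(K_h)$ is \emph{$\delta$-flat at $(x,\nu)$} if, for all sufficiently small $r$ and all $h\ge h(r)$, there is a $\delta$-Lipschitz function $f:\nu^\perp\to[-\delta,\delta]$ with
\[
\Hn\big(\{y\in\nu^\perp:\ |y|<1,\ x+r(y+f(y)\nu)\notin K_h\}\big)\le\delta .
\]
No condition is imposed on the rest of $K_h$.

\begin{theorem}\label{t:transfer}
Let $K_h$ and $\Gamma$ be cracks. Assume that for every $\delta>0$ there is a Borel set $\Gamma^\delta\subset\Gamma$ with $\Hn(\Gamma\setminus\Gamma^\delta)\le\delta$ such that $(K_h)$ is $\delta$-flat at $(x,\nu_\Gamma(x))$ for all $x\in\Gamma^\delta$. Then for all $t\in[0,T]$ and $v\in\calA$
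\[
\limsup_{h\to\infty}\inf_{v'\in\calA}\big(\calW(t,v')+\Hn(J_{v'}\setminus K_h)\big)\le\calW(t,v)+\Hn(J_v\setminus\Gamma).
\]
\end{theorem}

The proof needs two lemmas. The first one takes material which enters a half-space at unit speed through a small set, and slows it down without any strain. Because of the bound in the definition of $\calA$, the speed has to be controlled everywhere.

\begin{lemma}\label{l:drain}
Let $d=n-1$, $\kappa\in(0,1]$ and $L\in\{2^{-j}:j\in\N\}$. Let $\calQ$ be a family of disjoint dyadic cubes of $\R^d$ of side at most $L$. Assume that their union $E$ is bounded, that $|E|\le\kappa L^d$, and that $m:=\sum_{Q\in\calQ}\ell(Q)^{d-1}<\infty$. Then there is $z\in SBV_{\rm loc}(\R^n;\R^n)$ with $\nabla z=0$ a.e.\ and $\Div z=\calH^d\res(E\times\{0\})$ such that, with $c=c(n)$:
\begin{itemize}
\item[\rm(1)] $z=0$ outside $E_L\times[0,\infty)$, where $E_L$ is the union of the dyadic cubes of side $L$ which meet $E$;
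\item[\rm(2)] $|z|\le c$ everywhere, and $|z|\le\kappa$ on $\{x_n>L\}$;
\item[\rm(3)] $\calH^d(J_z\cap\{x_n<2\})\le cm/\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
For a $d$-dimensional cube or simplex $X\subset\R^n$ let $\mu_X$ be the uniform probability measure on $X$. We first connect two cubes. Let $X$ and $X'$ be axis-parallel horizontal $d$-cubes with sides $l$ and $l'$ and at heights which differ by $s>0$. Assume that their projections on $\R^d$ lie in a cube of side $2s$. We claim that there is a field $\zeta$, which is a sum of $n!$ fields, each constant on a simplex contained in the convex hull of $X\cup X'$ and zero outside it, with
\begin{equation}\label{e:funnel}
\Div\zeta=\mu_X-\mu_{X'},\qquad|\zeta|\le c\min\{l,l'\}^{-d},\qquad\|\zeta\|_{L^1}\le cs,
\end{equation}
and such that the simplexes have total perimeter at most $cs\max\{l,l'\}^{d-1}$.

To see this, let $[p_0,\dots,p_d]$ and $[p_0',\dots,p_d']$ be the simplexes of the Freudenthal partitions of $X$ and $X'$ which belong to the same permutation. Set
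\[
T_i:=[p_0',\dots,p_i',p_i,\dots,p_d],\qquad F_i:=[p_0',\dots,p_{i-1}',p_i,\dots,p_d],
\]
for $0\le i\le d$ and $0\le i\le d+1$ respectively. Then $|T_i|=s\,(l')^il^{d-i}/n!$, and $T_i$ has perimeter at most $cs\max\{l,l'\}^{d-1}$. The vector $p_i'-p_i$ is parallel to all faces of $T_i$ except $F_i$ and $F_{i+1}$, and has length at most $cs$. Hence
\[
\Div\Big(\frac{p_i'-p_i}{n|T_i|}1_{T_i}\Big)=\mu_{F_i}-\mu_{F_{i+1}} .
\]
Summing over $i$ and averaging over the permutations proves the claim.

Let now $\calR$ be the family of the dyadic cubes of side at most $L$ which contain a cube of $\calQ$. For $R\in\calR$ set $\Phi_R:=|E\cap R|$. Let $\tilde R$ be the cube concentric with $R$ of volume $\min\{|R|,\Phi_R/\kappa\}$. Then $|\tilde R|\ge\Phi_R$, and $\tilde Q=Q$ for $Q\in\calQ$. If $\ell(R)<L$, let $R^*$ be the dyadic parent of $R$, and let $\zeta_R$ be the field of the claim for $X=\tilde R\times\{\ell(R)\}$ and $X'=\widetilde{R^*}\times\{2\ell(R)\}$. We define
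\[
z:=\sum_{Q\in\calQ}e_n1_{Q\times(0,\ell(Q))}+\sum_{R\in\calR,\ \ell(R)<L}\Phi_R\zeta_R+\sum_{R\in\calR,\ \ell(R)=L}\kappa e_n1_{\tilde R\times(L,\infty)} .
\]
In the last sum $\kappa=\Phi_R/|\tilde R|$, because $|E|\le\kappa L^d$. Since $\Phi_R=\sum_{Q\subset R}|Q|$, we can rewrite $z$ as $\sum_{Q\in\calQ}|Q|z_Q$. Here $z_Q$ carries a unit flux from $Q\times\{0\}$ to infinity through the ancestors of $Q$, so that $\Div z_Q=\mu_{Q\times\{0\}}$. The series converges in $L^1_{\rm loc}$ by \eqref{e:funnel}, which gives the formula for $\Div z$.

Property (1) is clear. The field $\zeta_R$ is supported in $\overline{R^*}\times[\ell(R),2\ell(R)]$, and up to null sets these boxes have overlap at most $2^d$. Moreover $\Phi_R|\zeta_R|\le c$, since both $\tilde R$ and $\widetilde{R^*}$ have volume at least $\Phi_R$. This proves (2). Finally,
\[
\ell(\tilde R)^{d-1}\le(\Phi_R/\kappa)^{(d-1)/d}\le\kappa^{-1}\sum_{Q\in\calQ,\ Q\subset R}\ell(Q)^{d-1}.
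\]
Hence the simplexes of all the $\zeta_R$ with $\ell(R)=s$ have total perimeter at most $csm/\kappa$, which is summable over dyadic $s<L$. The prisms in the other two sums contribute at most $cm/\kappa$ in $\{x_n<2\}$. Therefore $z\in SBV_{\rm loc}$, $\nabla z=0$ a.e., and (3) holds.
\end{proof}

The second lemma moves a strictly open crack from one graph to another. We write $G_f$ for the graph of a function $f$.

\begin{lemma}\label{l:local}
Let $\eta\in(0,M/2)$ and $\beta\in(0,1/8)$. There is $\delta\in(0,\beta/2)$ with the following property. Let $Q:=(-1,1)^n$, and let $f,\tilde f:(-1,1)^{n-1}\to[-\delta,\delta]$ be $\delta$-Lipschitz. Let $y\in SBD^p(Q)$ and $y^\pm\in\R^n$ satisfy
\begin{itemize}
\item[\rm(a)] $|y|\le M-2\eta$ and $|y^\pm|\le M-2\eta$;
\item[\rm(b)] $\Divj y\ge0$, $[y]\cdot\nu_y\ge\eta$ $\Hn$-a.e.\ on $G_f$, and $(y^+-y^-)\cdot e_n\ge\eta$;
\item[\rm(c)] $\sum_\pm\|y-y^\pm\|_{L^1(Q\cap\{\pm x_n>0\})}+\|e(y)\|_{L^p(Q)}+\Hn(J_y\setminus G_f)\le\delta$.
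\end{itemize}
Then there is $\tilde y\in SBD^p(Q)$, equal to $y$ outside a compact subset of $Q$, with
\[
|\tilde y|\le M,\quad\Divj\tilde y\ge0,\quad\|e(\tilde y)\|_{L^p(Q)}\le c\|e(y)\|_{L^p(Q)},\quad\Hn(J_{\tilde y}\setminus G_{\tilde f})\le c\beta,
\]
where $c=c(n,p)$. If moreover $y=0$ below $G_f$, $y^-=0$ and $\tilde f\ge f$, one can achieve $\tilde y=0$ below $G_f$.
\end{lemma}

\begin{proof}
We shall fix $N\in\N$ and $\kappa\in(0,1]$ depending on $n$, $M$ and $\eta$, then a dyadic $L<\beta/(4N)$, and finally $\delta$. Constants denoted by $C$ may depend on all parameters except $\delta$.

\emph{Step 1. Sobolev functions on the two sides.}
Let $A^+:=(-1,1)^{n-1}\times(\delta,\delta+\frac12)$ and $A^-:=-A^+$. These are translates of a fixed box. Theorem \ref{t:CCS} and Korn's inequality give sets $\omega^\pm\subset A^\pm$ with $\Per(\omega^\pm)\le c\delta$, infinitesimal rigid motions $a^\pm$, and functions $b^\pm$ such that
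\[
y=a^\pm+b^\pm\ \text{ on }A^\pm\setminus\omega^\pm,\qquad\|b^\pm\|_{W^{1,p}(Q)}\le c\|e(y)\|_{L^p(Q)}\le c\delta .
\]
Here $b^\pm$ has been extended from $A^\pm$ to $Q$. By (c) the affine map $a^\pm-y^\pm$ has norm at most $c\delta$ in $L^1(A^\pm\setminus\omega^\pm)$. Since $|\omega^\pm|\le c\delta$, this gives $|a^\pm-y^\pm|\le c\delta$ on $Q$.

By the coarea formula there is $\lambda\in(\eta/32,\eta/16)$ such that the sets $Z^\pm:=\omega^\pm\cup(A^\pm\cap\{|b^\pm|>\lambda\})$ satisfy $\Per(Z^\pm)\le C\delta$. Let $\Pi$ be the projection onto the ball $\{|\cdot|\le\lambda\}$ and set $\bar y^\pm:=a^\pm+\Pi(b^\pm)\in W^{1,p}(Q;\R^n)$. For small $\delta$,
\begin{equation}\label{e:ybar}
|\bar y^\pm-y^\pm|\le\eta/8,\qquad\bar y^\pm=y\text{ on }A^\pm\setminus Z^\pm,\qquad\|e(\bar y^\pm)\|_{L^p}\le c\|e(y)\|_{L^p}.
\end{equation}

Let $\chi:\R^{n-1}\to[0,1]$ be $(1/\beta)$-Lipschitz, with $\chi=1$ for $|x'|_\infty\le1-4\beta$ and $\chi=0$ for $|x'|_\infty\ge1-3\beta$. The function $\hat f:=f+\chi(\tilde f-f)$ is $C\delta$-Lipschitz and $|\hat f|\le\delta$. We set $\bar y:=\bar y^+$ above $G_{\hat f}$ and $\bar y:=\bar y^-$ below it. By (b) and \eqref{e:ybar}, the normal jump of $\bar y$ on $G_{\hat f}$ is at least $\eta-\eta/4-C\delta\ge\eta/2$.

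\emph{Step 2. Interpolation by a step function.}
For $k=1,\dots,N$ we pick
\[
s_k\in1-2\beta+\frac\beta N\Big(k-1,k-\frac12\Big),\qquad P_k:=\{x:|x'|_\infty+2|x_n|<s_k\}.
\]
The boundary of $P_k$ consists of $4(n-1)$ convex faces $F$. Each is contained in the graph of an affine function $l_F$ of slope $1/2$. Let $\pi(x):=x'$. By Fubini's theorem and the slicing of sets of finite perimeter by parallel hyperplanes, we can choose $s_k$ with these properties:
\begin{itemize}
\item $\partial P_k$ meets $J_y\cup G_{\hat f}$ in an $\Hn$-null set;
\item both traces of $y-\bar y$ on $\partial P_k$ vanish a.e.\ outside the set $Z:=Z^+\cup Z^-\cup\{|x_n|\le\delta\}$;
\item the sets $\pi(F\cap Z^\pm)$ have perimeter at most $C\delta$ in $\R^{n-1}$.
\end{itemize}
For the last one we use that intersecting with a convex set does not increase the perimeter. By the isoperimetric inequality, $\Hn(\partial P_k\cap Z)\le C\delta$.

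Define $\varphi:=\frac1N\sum_k1_{P_k}$ and $y^1:=\varphi\bar y+(1-\varphi)y$. Then $|y^1|\le M-\eta$, and $e(y^1)=\varphi e(\bar y)+(1-\varphi)e(y)$. Since $2\delta<\beta$, the graphs $G_f$ and $G_{\hat f}$ coincide in $\{\varphi<1\}$. Therefore
\begin{equation}\label{e:y1}
\Divj y^1\ge\frac\eta2\,\Hn\res G_{\hat f}-\frac{2M}N\sum_k\Hn\res(\partial P_k\cap Z),
\end{equation}
and $J_{y^1}\subset G_{\hat f}\cup(J_y\setminus G_f)\cup\bigcup_k(\partial P_k\cap Z)$.

\emph{Step 3. Removal of the overlap.}
We treat the region $Q^+$ of $Q$ above $G_{\hat f}$. Let $F$ be a face of some $P_k$ contained in $\{x_n\ge0\}$. We cover $\pi(F\cap Z^+)$ by dyadic cubes as in \eqref{e:boxing}, so that $\sum\ell(\cdot)^{n-2}\le C\delta$. For small $\delta$ these cubes satisfy the assumptions of Lemma \ref{l:drain}; if $n=2$ there are none. Let $z_F$ be the push-forward of the field of that lemma under the volume-preserving affine map $(x',s)\mapsto(x',l_F(x')-s)$. Then
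\[
\Div z_F\ge\tfrac12\Hn\res(F\cap Z^+),\qquad\Hn(J_{z_F}\cap Q^+)\le C\delta .
\]
Moreover $|z_F|\le c$, and $|z_F|\le c\kappa$ outside the layer $\{0\le l_F(x')-x_n\le L\}$. For the other faces we set $z_F:=0$.

To deal with the strip $\{|x_n|\le\delta\}$ we use, for every face $F$, the field $z_F^0$ which equals $-e_n$ on
\[
\{x:\ x'\in\pi(F\cap\{|x_n|\le\delta\}),\ x_n<l_F(x')\}
\]
and vanishes elsewhere. It satisfies $\Div z_F^0\ge\frac12\Hn\res(F\cap\{|x_n|\le\delta\})$ and $\Hn(J_{z_F^0}\cap Q^+)\le c\delta$. We set
\[
z:=\frac{4M}N\sum_F(z_F+z_F^0)\qquad\text{in }Q^+,
\]
the sum being over the faces of all the $P_k$. Below $G_{\hat f}$ we define $z$ by the symmetric construction. Then $z\in SBV(Q;\R^n)$ has compact support, by Lemma \ref{l:drain}(1) and $L<\beta/4$. Also $\nabla z=0$ a.e., $\Hn(J_z\setminus G_{\hat f})\le C\delta$, and
\begin{equation}\label{e:z}
\Divj z\ge\frac{2M}N\sum_k\Hn\res(\partial P_k\cap Z)-2\|z\|_{L^\infty}\Hn\res G_{\hat f}.
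\end{equation}

Corresponding faces of different $P_k$ lie in parallel hyperplanes at vertical distance at least $\beta/(4N)>L$. Hence each point belongs to at most $2(n-1)$ of the layers in which $|z_F|$ may exceed $c\kappa$. For small $\delta$, the fields $z_F^0$ which belong to different $k$ have disjoint supports. It follows that
\[
\|z\|_{L^\infty}\le c(n)M\Big(\frac1N+\kappa\Big).
\]
We fix $N$ and $\kappa$ so that the right-hand side is at most $\eta/8$.

The function $\tilde y:=y^1+z$ then satisfies $|\tilde y|\le M$, and $\Divj\tilde y\ge0$ by \eqref{e:y1} and \eqref{e:z}. Its strain is $e(y^1)$, and
\[
\Hn(J_{\tilde y}\setminus G_{\tilde f})\le\Hn(G_{\hat f}\setminus G_{\tilde f})+C\delta\le c\beta+C\delta .
\]
This proves the first assertion for small $\delta$. For the second one we take $\bar y^-:=0$ and $Z^-:=\emptyset$. Then $\hat f\ge f$ and $y^1=0$ below $G_{\hat f}$. There is no overlap to remove in that region, and we take $z=0$ there.
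\end{proof}

\begin{proof}[Proof of Theorem \ref{t:transfer}]
Fix $\eps\in(0,1/8)$. We first open the crack slightly. For $\Hn$-a.e.\ $x\in\Gamma\cap J_v$ there is a $C^1$ hypersurface through $x$ whose symmetric difference with $\Gamma\cap J_v$ has zero $(n-1)$-density at $x$. If $x\in\partial U$ we may take $\partial U$ as this hypersurface. By Besicovitch's theorem there are finitely many disjoint closed balls $B_j\subset\Omega$ with the following properties.
\begin{itemize}
\item Each $B_j$ is divided into two parts $B_j^\pm$ by a $C^1$ graph $\Sigma_j\subset B_j$. The normal $\nu$ pointing into $B_j^+$ satisfies $\nu\cdot\nu_j\ge1/2$ for a fixed unit vector $\nu_j$.
\item Either $B_j\cap U=\emptyset$ or $B_j\cap U=B_j^-$.
\item $\Hn\big((\Gamma\cap J_v)\triangle\bigcup_j\Sigma_j\big)\le\eps$.
\end{itemize}
Let $B_j'$ be slightly smaller concentric open balls, so that $\Sigma:=\bigcup_j(\Sigma_j\cap B_j')$ satisfies $\Hn(\bigcup_j\Sigma_j\setminus\Sigma)\le\eps$. Let $\psi_j$ be smooth with compact support in the interior of $B_j$, with $0\le\psi_j\le1$ and $\psi_j=1$ on $B_j'$. For $\vartheta\in(0,1)$ set
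\[
v^1:=(1-\vartheta)v+\frac{\vartheta M}2\sum_j\psi_j\nu_j1_{B_j^+},\qquad\eta:=\frac{\vartheta M}4 .
\]
Then $v^1\in\calA$, $|v^1|\le M-2\eta$, and $[v^1]\cdot\nu\ge\eta$ a.e.\ on $\Sigma$. For small $\vartheta$,
\begin{equation}\label{e:v1}
\calW(t,v^1)\le\calW(t,v)+\eps,\qquad\Hn\big(J_{v^1}\setminus(\Sigma\cap\Gamma)\big)\le\Hn(J_v\setminus\Gamma)+4\eps .
\end{equation}

Let $\delta<\eps$ be given by Lemma \ref{l:local} for this $\eta$ and for $\beta=\eps$, and set $\delta':=n^{-n}\delta$. At $\Hn$-a.e.\ $x\in\Sigma\cap\Gamma^{\delta'}$ we have $\nu_\Gamma(x)=\pm\nu(x)$, the function $v^1$ has one-sided limits whose jump has normal component at least $\eta$, and
\[
\int_{B_r(x)}|e(v^1)|^p\,dy+\Hn\big(B_r(x)\cap J_{v^1}\setminus\Sigma\big)=o(r^{n-1}).
\]
Consider the cube with center $x$, side $2r$ and a face orthogonal to $\nu(x)$. We rescale it to $Q$, so that $\nu(x)$ becomes $e_n$, and rotate the values of $v^1$ accordingly. For all small $r$ the resulting function $y$ satisfies (a)--(c), where $G_f$ is the rescaled $\Sigma$.

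By $\delta'$-flatness at radius $\sqrt n\,r$, for large $h$ there is a $\delta$-Lipschitz $\tilde f$ with $|\tilde f|\le\delta$ whose graph lies in the rescaled $K_h$, except over a set of measure $\delta$. If $x\in\partial U$ we replace $\tilde f$ by $\max\{\tilde f,f\}$. This does not affect the points of the graph in $K_h$, because $K_h\cap U=\emptyset$.

By the Vitali--Morse covering theorem there are finitely many disjoint cubes $Q_i$ of this type, with sides $2r_i$ as small as we like, which cover $\Sigma\cap\Gamma^{\delta'}$ up to a set of measure $\eps$. We have $\sum_ir_i^{n-1}\le\Hn(\Sigma)\le\Hn(J_v)+1$. For large $h$ we modify $v^1$ in each $Q_i$ by Lemma \ref{l:local}, and obtain $v_h\in\calA$. By \eqref{e:v1},
\[
\Hn(J_{v_h}\setminus K_h)\le\Hn(J_v\setminus\Gamma)+6\eps+c\eps\sum_ir_i^{n-1},
\]
and by \eqref{e:W},
\[
\calW(t,v_h)\le\calW(t,v)+\eps+c\int_{\bigcup_iQ_i}\big(1+|e(v^1)|^p+|e(g(t))|^p\big)\,dx .
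\]
The last term is at most $\eps$ if $\max_ir_i$ is small, since $|\bigcup_iQ_i|\le c(\Hn(J_v)+1)\max_ir_i$. As $\eps$ is arbitrary, the proof is complete.
\end{proof}

We turn to the second ingredient. It is essential that $\eps$ below does not depend on the size of the limiting jump, since the theorem will be applied close to the crack front.

\begin{theorem}\label{t:flat}
For every $\delta\in(0,1)$ there is $\eps=\eps(n,\delta)>0$ with the following property. Let $B$ be the open unit ball and $D:=B\cap\{x_n=0\}$. Let $y_k\in SBD(B)$ converge in $L^1$ to the function which equals $y^\pm$ on $\{\pm x_n>0\}$, where $y^+\ne y^-$ are constants. Assume that
\[
\|e(y_k)\|_{L^1(B)}\to0,\qquad\limsup_{k\to\infty}\Hn(J_{y_k})\le(1+\eps)\Hn(D).
\]
Then for all large $k$ there is a $\delta$-Lipschitz $f_k:\R^{n-1}\to[-\delta,\delta]$ with
\[
\big|\{x':\ |x'|<1,\ (x',f_k(x'))\notin J_{y_k}\}\big|\le\delta .
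\]
\end{theorem}

\begin{proof}
We may assume that $y^-=0$ and $y^+=b$ with $|b|=1$. We fix Borel representatives, and write $J:=J_{y_k}$, $\nu$ for its normal, and $|D|:=\Hn(D)$. We shall choose $\sigma$ small depending on $n$ and $\delta$, then $\gamma\ll\sigma^n$, and finally $\eps$. Constants $c$ depend on $n$ and $\delta$, while constants $C$ may also depend on $\sigma$ and $\gamma$.

\emph{Step 1. Most chords cross $J$ once.}
Let $\xi$ be a unit vector with $\xi_n>0$. We call a chord of $B$ with direction $\xi$ \emph{regular} if
\begin{itemize}
\item it meets $D$, and it meets $J$ in exactly one point $z$, with $|z_n|\le\gamma$;
\item $|y_k\cdot\xi|\le\gamma$ a.e.\ on the chord before $z$, and $|(y_k-b)\cdot\xi|\le\gamma$ a.e.\ after $z$.
\end{itemize}
Let $G(\xi)$ be the set of points of $J$ on regular chords with direction $\xi$. We measure families of chords by their projection on $\xi^\perp$. Then the chords which meet $D$ have measure $\xi_n|D|$. By the area formula, the regular ones have measure $m(\xi):=\int_{G(\xi)}|\nu\cdot\xi|\,d\Hn$, and $I(\xi):=\int_J|\nu\cdot\xi|\,d\Hn$ is the integral of the number of intersections with $J$.

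Assume that $b\cdot\xi\ne0$. Every subsequence has a further subsequence along which, on a.e.\ chord meeting $D$, the functions $y_k\cdot\xi$ converge in $L^1$ to a nonconstant step function and their approximate derivatives tend to $0$ in $L^1$. For large $k$, such a chord is either regular or meets $J$ at least twice. Hence $I(\xi)\ge m(\xi)+2(\xi_n|D|-m(\xi))-o(1)$ as $k\to\infty$, that is,
\begin{equation}\label{e:chords}
0\le\int_{J\setminus G(\xi)}|\nu\cdot\xi|\,d\Hn\le2\big(I(\xi)-\xi_n|D|\big)+o(1).
\end{equation}
The functions $I$ are Lipschitz, uniformly in $k$. Therefore, for large $k$,
\begin{equation}\label{e:I}
I(\xi)\ge\xi_n|D|-\eps\quad\text{for all }\xi,\qquad\int_J(1-|\nu_n|)\,d\Hn\le c\eps,
\end{equation}
where the second inequality follows from the first with $\xi=e_n$. The integral of $|\nu\cdot\xi|$ over the upper hemisphere $S^+$ does not depend on $\nu$. Integrating \eqref{e:chords} and using dominated convergence, we obtain for large $k$
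\begin{equation}\label{e:crofton}
\int_{S^+}\int_{J\setminus G(\xi)}|\nu\cdot\xi|\,d\Hn\,d\xi\le c\eps .
\end{equation}
From now on such a $k$ is fixed.

\emph{Step 2. The good points.}
Fix linearly independent unit vectors $\zeta_1,\dots,\zeta_n$ with $|\zeta_i-e_n|\le1/4$. Let $\zeta_0$ minimize $|b\cdot\zeta|$ among the unit vectors $\zeta$ with $\zeta_n\ge\delta/2$. By \eqref{e:crofton} there are unit vectors $\xi_i$, $0\le i\le n$, with $|\xi_i-\zeta_i|\le\sigma$ and $\int_{J\setminus G(\xi_i)}|\nu\cdot\xi_i|\,d\Hn\le C\eps$. Let $G^0$ be the set of the $z\in\bigcap_{i=0}^nG(\xi_i)$ such that
\[
|\nu(z)\pm e_n|\le\sigma\ \text{ for one choice of sign},\qquad\Hn(\{\xi\in S^+:z\notin G(\xi)\})\le\gamma .
\]
The condition on the normal implies $|\nu\cdot\xi_i|\ge\delta/4$ for all $i$. A subset of $S^+$ of measure larger than $\gamma$ contributes at least $\gamma^2/c$ to the integral of $|\nu\cdot\xi|$. Hence \eqref{e:I} and \eqref{e:crofton} give $\Hn(J\setminus G^0)\le C\eps$.

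Let $\pi_i$ be the projection onto $\{x_n=0\}$ along $\xi_i$. It is injective on $G^0$ and maps $G^0$ into $D$. By the area formula and \eqref{e:I}, the set $D\setminus\pi_i(G^0)$ has measure at most $C\eps$. Let $G$ be the set of the $x\in G^0$ with $|x|\le1-\sigma$ such that
\begin{equation}\label{e:maximal}
\Hn\big(B_r(\pi_ix)\cap D\setminus\pi_i(G^0)\big)\le\gamma r^{n-1}\qquad\text{for all }r>0,\ 1\le i\le n .
\end{equation}
The weak-type inequality for the maximal function and the area formula give
\begin{equation}\label{e:G}
\Hn(J\setminus G)\le c\sigma+C\eps .
\end{equation}

\emph{Step 3. Steep segments are almost orthogonal to $b$.}
Let $x\in G$ and $0<\rho\le2\gamma$. We claim that if $z^1,z^2\in G^0$ lie within distance $2\rho/\delta$ of $x$ and $z^2_n-z^1_n\ge\rho/4$, then
\begin{equation}\label{e:steep}
|b\cdot(z^2-z^1)|\le c\sigma\rho .
\end{equation}
Let $V$ be the ball of radius $\sigma\rho$ centered at the midpoint of $z^1$ and $z^2$. Since $\gamma\ll\sigma$, we have $V\subset B$ and $\pi_i(V)\subset D$. For $q\in V$, the directions $\theta_1$ of $q-z^1$ and $\theta_2$ of $z^2-q$ belong to $S^+$. They differ by at most $c\sigma$ from the direction $\theta$ of $z^2-z^1$.

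By polar coordinates and the definition of $G^0$, the points $q\in V$ with $z^1\notin G(\theta_1)$ or $z^2\notin G(\theta_2)$ have volume at most $c\gamma\rho^n$. By \eqref{e:maximal}, the same bound holds for the points with $\pi_iq\notin\pi_i(G^0)$ for some $1\le i\le n$. As $\gamma\ll\sigma^n$, Fubini's theorem gives a point $q\in V$ with
\[
|(y_k(q)-b)\cdot\theta_1|\le\gamma,\qquad|y_k(q)\cdot\theta_2|\le\gamma,\qquad|y_k(q)\cdot\xi_i|\le1+\gamma\quad(1\le i\le n).
\]
The last inequalities give $|y_k(q)|\le c$. The first two then give $|b\cdot\theta|\le c\sigma$, which proves \eqref{e:steep}.

\emph{Step 4. There are no steep segments.}
Let $x\in G$. Assume by contradiction that there are points $z\in G^0\setminus\{x\}$ with $|z_n-x_n|\ge\frac\delta2|z-x|$. Let $\rho\in(0,2\gamma]$ be the supremum of $|z_n-x_n|$ over all of them, and fix one, $z$, with $|z_n-x_n|\ge\rho/2$. Then $|z-x|\le2\rho/\delta$, so $|b\cdot(z-x)|\le c\sigma\rho$ by \eqref{e:steep}. The choice of $\zeta_0$ now implies $|b\cdot\xi_0|\le c\sigma$.

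Consider $A:=\{q\in G^0:|\pi_1q-\pi_1x|\le\rho\}$. By \eqref{e:maximal}, $\Hn(A)\ge\rho^{n-1}/c$. For $q\in A$ we have $|q'-x'|\le\rho+\frac12|q_n-x_n|$. If $|q_n-x_n|>\rho$, then $|q-x|\le2|q_n-x_n|$, contrary to the definition of $\rho$. Hence $|q_n-x_n|\le\rho$ and $|q-x|\le2\rho$.

The height of $q$ differs by at least $\rho/4$ from that of $x$ or from that of $z$. In both cases \eqref{e:steep} gives $|b\cdot(q-x)|\le c\sigma\rho$. Thus $A$ is contained in a ball of radius $2\rho$ and in a slab of thickness $c\sigma\rho$ orthogonal to $b$. Since $|b\cdot\xi_0|\le c\sigma$, the orthogonal projection of $A$ on $\xi_0^\perp$ has measure at most $c\sigma\rho^{n-1}$. This projection is injective on $A$, and $|\nu\cdot\xi_0|\ge\delta/4$ on $A$. Therefore $\Hn(A)\le c\sigma\rho^{n-1}$, which is a contradiction for small $\sigma$.

It follows that $|z_n-x_n|\le\delta|z'-x'|$ for all $x,z\in G$. Hence $G$ lies in the graph of a $\delta$-Lipschitz function with values in $[-\gamma,\gamma]$. By \eqref{e:I} and \eqref{e:G}, the vertical projection of $G$ is a subset of $D$ of measure at least $(1-\sigma)\Hn(G)\ge|D|-c\sigma-C\eps$. This is at least $|D|-\delta$ for suitable $\sigma$ and $\eps$.
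\end{proof}

We need one more fact: along stable states, the stress changes little as long as the crack grows little. In the rest of the paper constants may depend on all the data. We set $a:=\alpha/(1+\alpha)$, and let $\calH(F):=\int_\Omega W(x,F)\,dx$ for $F\in L^p(\Omega;\Msym)$. By \eqref{e:W} and H\"older's inequality, the differential $D\calH:L^p\to L^{p'}$ is $\alpha$-H\"older continuous on bounded sets. For $F,F'$ in a bounded set we have
\begin{equation}\label{e:bregman}
\|D\calH(F)-D\calH(F')\|_{L^{p'}}\le c\big(\calH(F)-\calH(F')-\langle D\calH(F'),F-F'\rangle\big)^a .
\end{equation}
Indeed, call $b$ the quantity in parentheses, and let $\|Z\|_{L^p}=1$ and $\lambda\in(0,1]$. We bound $\calH(F-\lambda Z)$ from below by convexity at $F'$ and from above by expansion at $F$. This gives $\lambda\langle D\calH(F)-D\calH(F'),Z\rangle\le b+c\lambda^{1+\alpha}$. It suffices to take $\lambda=\min\{1,b^{1/(1+\alpha)}\}$, or to let $\lambda\to0$ if $b=0$.

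For a partition $\calP=\{0=t_0<\dots<t_m\}$ of a subinterval of $[0,T]$ we write
\[
\rho_i:=\int_{t_{i-1}}^{t_i}\|e(\dot g(\tau))\|_{L^p}\,d\tau,\qquad|\calP|:=\max_i\rho_i .
\]

\begin{lemma}\label{l:riemann}
Let $(w(\tau),K(\tau))$, $0\le\tau\le t_m$, be a family with $K$ increasing and $\Hn(K(t_m))\le c_0$. Assume that for $\tau\in[t_{i-1},t_i]$ the pair $(w(\tau),K(\tau))$ is stable at some time in $[t_{i-1},t_i]$. Set $S_i(\tau):=S(\tau_i,w(t_i))$, where either $\tau_i=\tau$ or $\tau_i=t_i$. Then $\tau\mapsto S(\tau,w(\tau))\in L^{p'}$ satisfies
\begin{equation}\label{e:osc}
\|S(\tau,w(\tau))-S_i(\tau)\|_{L^{p'}}\le c\big(\Hn(K(t_i)\setminus K(\tau))+\rho_i\big)^a
\end{equation}
for $\tau\in[t_{i-1},t_i]$. If this map is measurable, then
\begin{equation}\label{e:riemann}
\sum_i\int_{t_{i-1}}^{t_i}\Big|P(\tau,w(\tau))-\int_\Omega S_i(\tau):e(\dot g(\tau))\,dx\Big|\,d\tau\le c|\calP|^a,
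\end{equation}
where $c$ depends only on $c_0$ and the data.
\end{lemma}

\begin{proof}
Write $(w,K)$ and $(w',K')$ for the pairs at $\tau$ and $t_i$. Let them be stable at times $s$ and $s'$ in $[t_{i-1},t_i]$. Set $F:=e(g(s')+w)$ and $F':=e(g(s')+w')$. For $\lambda\in[0,1]$ the function $w'+\lambda(w-w')$ is in $\calA$ and jumps only on $K'$. Stability of $(w',K')$ therefore gives $\langle D\calH(F'),F-F'\rangle\ge0$. Stability of $(w,K)$, tested with $w'$, gives
\[
\calH(F)\le\calH(F')+\Hn(K'\setminus K)+c\rho_i .
\]
Now \eqref{e:osc} follows from \eqref{e:bregman}, because changing the time in $S$ within $[t_{i-1},t_i]$ produces an error of at most $c\rho_i^\alpha$. Set $k_i:=\Hn(K(t_i)\setminus K(t_{i-1}))$. By H\"older's inequality, the left-hand side of \eqref{e:riemann} is at most
\[
c\sum_i(k_i+\rho_i)^a\rho_i\le c\Big(\sum_i(k_i+\rho_i)\Big)^a\Big(\sum_i\rho_i^{1/(1-a)}\Big)^{1-a}\le c|\calP|^a .\qedhere
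\]
\end{proof}

We can now prove the existence theorem.

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1. Time discretization.}
For $h\in\N$ let $\tau_k:=k2^{-h}T$, and let $\calD$ be the set of all these times, for all $h$. Set $(w^0,K^0):=(w_0,\Gamma_0)$. By Theorem \ref{t:compact} we can choose inductively a minimizer $w^k$ of
\[
\calW(\tau_k,v)+\Hn(J_v\setminus K^{k-1}),\qquad v\in\calA,
\]
and we set $K^k:=K^{k-1}\cup J_{w^k}$. The pair $(w^k,K^k)$ is stable at time $\tau_k$. Let $(w_h(t),K_h(t)):=(w^k,K^k)$ for $\tau_k\le t<\tau_{k+1}$. We compare $w^k$ with $w^{k-1}$ and sum over $k$. For grid times $s<t$ this gives
\begin{equation}\label{e:discrete}
\calW(t,w_h(t))+\Hn(K_h(t)\setminus K_h(s))\le\calW(s,w_h(s))+\int_s^tP(\tau,w_h(\tau))\,d\tau .
\end{equation}
In particular $\Hn(K_h(T))\le c$.

By a diagonal argument we pass to a subsequence such that, for all $t\in\calD$,
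\begin{gather*}
w_h(t)\to w(t)\text{ in }L^1,\qquad e(w_h(t))\rightharpoonup e(w(t))\ \text{ and }\ |e(w_h(t))|\rightharpoonup\lambda_t\text{ in }L^p,\\
\Hn\res K_h(t)\overset*\rightharpoonup\mu_t\text{ as measures on }\Omega,
\end{gather*}
with $w(t)\in\calA$. The measures $\mu_t$ increase with $t$, and $\mu_0=\Hn\res\Gamma_0$. For all $t\in[0,T]$ we define
\[
\Gamma(t):=\Gamma_0\cup\bigcup_{s\in\calD,\ s\le t}J_{w(s)} .
\]
Theorem \ref{t:compact} gives $\mu_s\ge\Hn\res J_{w(s)}$. Therefore, for $t\in\calD$,
\begin{equation}\label{e:lsc}
\mu_t\ge\Hn\res\Gamma(t),\qquad\Hn(\Gamma(t))\le\liminf_{h\to\infty}\Hn(K_h(t)).
\end{equation}
Thus the sets $\Gamma(t)$ are cracks, and (1) holds.

\emph{Step 2. Cracks are created without loss of area.}
Let $\calP=\{0=t_0<\dots<t_m\}\subset\calD$, and consider the disjoint sets
\[
N_i:=J_{w(t_i)}\setminus\Big(\Gamma_0\cup\bigcup_{l<i}J_{w(t_l)}\Big),\qquad1\le i\le m .
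\]
We claim that
\begin{equation}\label{e:noloss}
\sum_{i=1}^m\mu_{t_i}(N_i)\le\sum_{i=1}^m\Hn(N_i)+c|\calP|^a .
\end{equation}
Let $h$ be so large that the $t_i$ are grid times, and set
\[
\Delta_h^i:=\calW(t_{i-1},w_h(t_i))+\Hn\big(K_h(t_i)\setminus K_h(t_{i-1})\big)-\calW(t_{i-1},w_h(t_{i-1})).
\]
By stability $\Delta_h^i\ge0$. By \eqref{e:discrete} and \eqref{e:riemann},
\begin{equation}\label{e:Delta}
\sum_i\Delta_h^i\le\sum_i\int_{t_{i-1}}^{t_i}\big(P(\tau,w_h(\tau))-P(\tau,w_h(t_i))\big)\,d\tau\le c|\calP|^a .
\end{equation}

Fix $i$ and write $s:=t_{i-1}$, $t:=t_i$. Let $X\subset\bigcup_{l\ge i}N_l$ be compact, and let $O\subset\Omega$ be an open set containing $X$. Let $\varphi\in C_c^\infty(O;[0,1])$ equal $1$ on an open set $O'\supset X$. We test the stability of $(w_h(s),K_h(s))$ with
\[
v_h:=\varphi w(t)+(1-\varphi)w_h(t)\in\calA .
\]
The term $\nabla\varphi\odot(w(t)-w_h(t))$ tends to $0$ in $L^p$, since both functions are bounded by $M$. As $W$ is convex and nonnegative,
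\[
\calW(s,v_h)\le\calW(s,w_h(t))+\int_OW(x,e(g(s)+w(t)))\,dx+o(1).
\]
Moreover
\[
J_{v_h}\setminus K_h(s)\subset(J_{w(t)}\cap O)\cup\big((K_h(t)\setminus K_h(s))\setminus O'\big).
\]
Stability therefore yields
\begin{multline*}
\Hn\big((K_h(t)\setminus K_h(s))\cap O'\big)\\
\le\Delta_h^i+\Hn(J_{w(t)}\cap O)+\int_OW(x,e(g(s)+w(t)))\,dx+o(1).
\end{multline*}
The lower limit of the left-hand side is at least $(\mu_t-\mu_s)(X)$. We let $O$ decrease to $X$, and use that $|X|=0$ and $J_{w(t)}\cap X\subset N_i$. Taking then the supremum over $X$ we obtain
\[
\sum_{l\ge i}(\mu_{t_i}-\mu_{t_{i-1}})(N_l)\le\Hn(N_i)+\liminf_{h\to\infty}\Delta_h^i .
\]
Summing over $i$, and using $\mu_0(N_l)=0$ and \eqref{e:Delta}, we arrive at \eqref{e:noloss}.

\emph{Step 3. Stability at dyadic times.}
Let $t\in\calD$, $t>0$. We show that $K_h(t)$ and $\Gamma(t)$ satisfy the assumption of Theorem \ref{t:transfer}. Fix $\delta\in(0,1)$, and let $\eps$ be given by Theorem \ref{t:flat}. We choose a partition $\calP\subset\calD$ of $[0,t]$ such that
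\[
\Hn\Big(\Gamma(t)\setminus\Big(\Gamma_0\cup\bigcup_iN_i\Big)\Big)\le\delta/2,\qquad c|\calP|^a\le\eps\delta/2,
\]
with $c$ as in \eqref{e:noloss}.

At $\Hn$-a.e.\ point of $\Gamma_0$ the sequence $(K_h(t))$ is $\delta$-flat, since $\Gamma_0\subset K_h(t)$ is rectifiable. At $\Hn$-a.e.\ $x\in N_i$ the density
\[
\theta(x):=\lim_{r\to0}\frac{\mu_{t_i}(\overline B_r(x))}{\Hn(D)\,r^{n-1}}
\]
exists, and $\int_{N_i}\theta\,d\Hn\le\mu_{t_i}(N_i)$. By \eqref{e:lsc} we have $\theta\ge1$. By \eqref{e:noloss} it follows that $\theta\le1+\eps$ on $\bigcup_iN_i$ outside a set of measure $\delta/2$. After discarding a null set, at the remaining points $x\in N_i$ we also have $\int_{B_r(x)}\lambda_{t_i}\,dy=o(r^{n-1})$, and $\nu_{\Gamma(t)}(x)$ is normal to $J_{w(t_i)}$.

Assume that $(K_h(t))$ is not $\delta$-flat at such a point $x$. Then there are radii $r_k\to0$ such that, for each $k$, no suitable graph exists for infinitely many $h$. If we pick $h_k$ large enough among these, the functions $y_k(z):=w_{h_k}(t_i)(x+r_kz)$ satisfy, after a rotation, all the assumptions of Theorem \ref{t:flat}. Since $J_{w_h(t_i)}\subset K_h(t)$, that theorem gives a contradiction.

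We can thus apply Theorem \ref{t:transfer}. By the stability of $(w_h(t),K_h(t))$, for all $v\in\calA$
\[
\calW(t,w(t))\le\liminf_{h\to\infty}\calW(t,w_h(t))\le\limsup_{h\to\infty}\calW(t,w_h(t))\le\calW(t,v)+\Hn(J_v\setminus\Gamma(t)).
\]
Hence $(w(t),\Gamma(t))$ is stable at time $t$. Taking $v=w(t)$, we see that the elastic energies converge. Together with the weak convergence of the strains and \eqref{e:bregman}, this gives
\begin{equation}\label{e:stress}
S(t,w_h(t))\to S(t,w(t))\quad\text{in }L^{p'},\qquad t\in\calD .
\end{equation}

\emph{Step 4. Stability at all times.}
Let $t\notin\calD$, and let $s_j\in\calD$ increase to $t$. By Theorem \ref{t:compact} a subsequence of $w(s_j)$ converges to a function in $\calA$, which we call $w(t)$. We have $J_{w(t)}\subset\Gamma(t)$, because $J_{w(s_j)}\subset\Gamma(t)$ for all $j$. Since $\Gamma(t)=\bigcup_j\Gamma(s_j)$, the inequality \eqref{e:stable} passes to the limit. This proves (2). By lower semicontinuity we also have
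\begin{equation}\label{e:left}
\calE(t)\le\liminf_{j\to\infty}\calE(s_j).
\end{equation}

\emph{Step 5. Energy balance.}
By (1) and (2), the estimate \eqref{e:osc} applies to $(w(\tau),\Gamma(\tau))$ for every partition. It shows that $\tau\mapsto S(\tau,w(\tau))$ is continuous in $L^{p'}$ wherever the monotone function $\Hn(\Gamma(\tau))$ is continuous. In particular this map is measurable, and \eqref{e:riemann} applies as well.

Let $t\in[0,T]$ and let $\calP$ be a partition of $[0,t]$. We test stability at $t_{i-1}$ with $w(t_i)$ and find
\[
\calE(t_i)-\calE(t_{i-1})\ge\calW(t_i,w(t_i))-\calW(t_{i-1},w(t_i))=\int_{t_{i-1}}^{t_i}P(\tau,w(t_i))\,d\tau .
\]
Summing, and letting $|\calP|\to0$ in \eqref{e:riemann}, we obtain
\[
\calE(t)\ge\calE(0)+\int_0^tP(\tau,w(\tau))\,d\tau .
\]

For the opposite inequality, let first $t\in\calD$ and $\calP\subset\calD$. We use \eqref{e:riemann} with $\tau_i=t_i$, both for $w_h$ and for $w$. By \eqref{e:stress} the corresponding sums converge, so that
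\[
\limsup_{h\to\infty}\Big|\int_0^t\big(P(\tau,w_h(\tau))-P(\tau,w(\tau))\big)\,d\tau\Big|\le c|\calP|^a .
\]
As $\calP$ is arbitrary, the left-hand side vanishes. Passing to the limit in \eqref{e:discrete} with $s=0$, and using \eqref{e:lsc}, we get
\[
\calE(t)\le\calE(0)+\int_0^tP(\tau,w(\tau))\,d\tau .
\]
By \eqref{e:left} this extends to all $t$, and (3) is proven. The resulting equality also forces $\Hn(K_h(t))\to\Hn(\Gamma(t))$ for $t\in\calD$.
\end{proof}

\end{document}
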